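\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\gdiff}{\mathrm{GDiff}}
\newcommand{\gvect}{\mathrm{GVect}}
\newcommand{\vol}{\mathrm{vol}_M}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Existence of geodesics for generalized fluid flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
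Izosimov and Khesin identified the Euler equations of generalized fluid flows with the geodesic equations on a groupoid of generalized diffeomorphisms, and asked for an existence theory in the spirit of Ebin and Marsden. We prove that on any closed Riemannian manifold a unique smooth geodesic issues from every initial velocity whose distribution is smooth and satisfies a Penrose stability condition. The underlying result is that the kinetic incompressible Euler equation is locally well-posed in Sobolev spaces for such data, with no loss of derivatives. Apart from a borderline case, the stability condition is also necessary for our estimates.
\end{abstract}

\tableofcontents

\section{Introduction}

The geometric theory of an ideal fluid rests on two theorems. Arnold \cite{Arn} showed that the Euler equation is the geodesic equation on the group of volume-preserving diffeomorphisms, and Ebin and Marsden \cite{EM} showed that its geodesics exist for a short time. Brenier's \emph{generalized flows} \cite{Br2} describe a fluid made of a continuum of interpenetrating phases with a common pressure. For these flows the counterpart of Arnold's theorem was found by Izosimov and Khesin \cite{IK}, with a groupoid in place of the group. The counterpart of the Ebin--Marsden theorem is the first open problem in \cite[Section 6]{IK}.

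Such a theorem cannot hold for all initial velocities, since phases streaming through each other may be unstable at arbitrarily high frequencies \cite{HN,Bar}. In this paper we prove it under a pointwise stability condition on the distribution of the phase velocities. To our knowledge, all earlier results on the Cauchy problem with several phases that give regular solutions for general classes of data require the data to be analytic.

\subsection{Geodesics on the groupoid of generalized diffeomorphisms}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$, and let $(A,da)$ be a finite measure space labelling the phases. A generalized flow consists of densities $\rho_a>0$, velocities $u_a$ and a pressure $p$, normalized to have zero mean, such that
\begin{equation}\label{eq:gf}
\partial_tu_a+\nabla_{u_a}u_a=-\nabla p,\qquad
\partial_t\rho_a+\dv(\rho_au_a)=0,\qquad \int_A\rho_a\,da=1 .
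\end{equation}
The groupoid $\gdiff(M)$ consists of families of diffeomorphisms $\phi_a$ carrying one family of densities $\mu_a=\rho_a\vol$ with $\int_A\mu_a\,da=\vol$ to another such family. Its algebroid $\gvect(M)$ consists of the families $(\rho_a,u_a)$ with $\int_A\rho_a\,da=1$ and $\dv\int_A\rho_au_a\,da=0$. (The mass of each phase is prescribed.)

\begin{theorem}[Izosimov--Khesin {\cite[Theorems 1.3, 1.4]{IK}}]\label{thm:IK}
System \eqref{eq:gf} is the geodesic equation of the right-invariant $L^2$-metric on the source fibers of $\gdiff(M)$. On $\gvect(M)^*$ it is the Hamiltonian equation of the kinetic energy.
\end{theorem}

We call a family \emph{uniformly smooth} if it is measurable in $a$ and each of its derivatives in $x$ (and in $t$, if present) is bounded uniformly in $a$. The \emph{velocity distribution} of $(\rho_a,u_a)$ is the measure
\[
f(x,v)=\int_A\rho_a(x)\,\delta\big(v-u_a(x)\big)\,da
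\]
on $TM$. We identify measures with their densities with respect to the Liouville measure $\vol\,dv$. For $x\in M$, a unit vector $\omega\in T_xM$ and $\re z>0$, set
\begin{equation}\label{eq:F}
\F_f(x,\omega,z):=\int_{T_xM}\frac{f(x,v)\,dv}{(z+i\ang{\omega,v})^2}.
\end{equation}
For compactly supported $f$ of class $C^3$ this function extends continuously to $\re z\ge0$, see Lemma \ref{lem:D}.

\begin{definition}
Such a distribution $f$ is \emph{stable} if $\F_f$ has no zeros with $\re z\ge0$. An element of $\gvect(M)$ is \emph{stable} if it is uniformly smooth and its velocity distribution is $C^\infty$ and stable.
\end{definition}

This is the form that the criterion of Penrose \cite{Pen} takes for system \eqref{eq:gf}, cf.\ \cite{HN,Bar}.

\begin{theorem}[= Theorem \ref{thm:geod}]\label{thm:A}
Every stable element of $\gvect(M)$ is the initial velocity of a unique uniformly smooth geodesic in $\gdiff(M)$, defined for $|t|\le T$ with some $T>0$. Equivalently, the Hamiltonian system of Theorem \ref{thm:IK} has a unique local trajectory through it.
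\end{theorem}

No smallness is assumed. For instance, $f$ is stable whenever it is log-concave on every tangent space. When $A$ is a ball with a suitable measure, the stable elements contain a nonempty open subset of $\gvect(M)$, whose closure contains the velocity field of every classical incompressible fluid (Proposition \ref{prop:open}).

\subsection{Sobolev setting for velocity distributions}

Let $\mathcal X$ be the geodesic vector field on $TM$. The velocity distribution of a generalized flow satisfies the \emph{kinetic incompressible Euler equation} \cite{Br1}
\begin{equation}\label{eq:ke}
\partial_tf+\mathcal Xf-\nabla p\cdot\nabla_vf=0,\qquad \int_{T_xM} f\,dv=1 .
\end{equation}
Initial data for \eqref{eq:ke} are \emph{admissible} if $\int f_0\,dv=1$ and $\dv\int vf_0\,dv=0$. Put $B_r:=\{|v|\le r\}\subset TM$ and
\[
s:=2d+5 .
\]
A \emph{solution} of \eqref{eq:ke} is a pair $f\in C_tH^s$, $p\in C_tC^2$, with $f$ supported in a fixed $B_\varrho$ and $p$ of zero mean. The margin of stability of an admissible $f_0$ is $\kappa(f_0):=\inf|(1+z)^2\F_{f_0}|$. It is positive exactly when $f_0$ is stable.

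\begin{theorem}[= Theorem \ref{thm:wp}]\label{thm:B}
For all $r,N,\kappa>0$ there is $T>0$ such that the following holds for admissible data $f_0$ supported in $B_r$ with $\|f_0\|_{H^s}\le N$ and $\kappa(f_0)\ge\kappa$.
\begin{enumerate}
\item Equation \eqref{eq:ke} has a unique solution on $[-T,T]$ with $f(0)=f_0$.
\item If $f_0\in H^n$ for an integer $n\ge s$, then $f\in C([-T,T];H^n)$ and
\begin{equation}\label{eq:tame}
\sup_t\|f(t)\|_{H^n}+\|p\|_{L^2_tH^{n+1/2}}\le C_n\|f_0\|_{H^n}.
\end{equation}
The map $f_0\mapsto f$ is continuous from $H^n$ to $C([-T,T];H^n)$. Smooth data give smooth solutions on the whole interval.
\item Any two such solutions satisfy
\begin{equation}\label{eq:lip}
\sup_t\|f(t)-f'(t)\|_{L^2}\le C\|f_0-f_0'\|_{L^2}.
\end{equation}
\end{enumerate}
The constants depend only on $M,r,N,\kappa$ and $n$.
\end{theorem}

\begin{theorem}[= Theorem \ref{thm:sharp}]\label{thm:C}
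If $f_0$ is smooth and admissible and $\F_{f_0}$ has a zero with $\re z>0$, then the conclusions of Theorem \ref{thm:B} fail in every $C^\infty$-neighborhood of $f_0$.
\end{theorem}

Thus the only smooth compactly supported distributions left undecided are those for which $\F_{f_0}$ has zeros, all of them on the imaginary axis.

Let us compare these statements with earlier work. On the flat torus, analytic solutions of \eqref{eq:gf} were constructed by Grenier \cite{Gr}, and those of \eqref{eq:ke} by Bossy, Fontbona, Jabin and Jabir \cite{BFJJ}; see the survey \cite{GI}. Han-Kwan and Nguyen \cite{HN} proved ill-posedness of \eqref{eq:ke} near unstable analytic profiles independent of $x$. Baradat \cite{Bar} extended this to measures, including all finite sums of at least two Dirac masses, so one cannot expect Theorem \ref{thm:A} for finitely many phases. These ill-posedness results have stronger conclusions than Theorem \ref{thm:C}, which in exchange applies to inhomogeneous data on any $M$. The recent finite-regularity theory of multiphase systems by Baradat, Ertzbischoff and Han-Kwan \cite{BEH} concerns forces that are one derivative smoother than the moments of $f$, whereas in \eqref{eq:ke} the force is one derivative rougher. Giannetto \cite{Gi} has extended the geometric description of Theorem \ref{thm:IK} to manifolds with boundary.

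The closest positive result concerns a different equation. For the Vlasov--Benney equation on the torus, where $p=\int f\,dv$ and there is no constraint, Han-Kwan and Rousset \cite{HR} showed that Penrose stable data in a weighted space $H^{2m}$ give solutions in $H^{2m-1}$. See also \cite{BB} for $d=1$, and \cite{EH}, which treats a spray model and refers to unpublished work on optimal stability conditions. We take from \cite{HR} the strategy of reducing to a Volterra equation whose symbol is the Penrose function, and our Lemma \ref{lem:avg} is a version of their averaging estimate.

Two further steps are needed here. First, the usual Poisson equation for the pressure leads to the symbol $z^2\F_f$, which vanishes at $z=0$ however stable $f$ is. We replace it by an equivalent pressure law with symbol $(1+z)^2\F_f$. This is a pseudodifferential form of Baumgarte's stabilization of constraints in mechanics \cite{Bau}. Second, we measure the pressure in $L^2_tH^{n+1/2}$, the space suggested by velocity averaging \cite{GLPS}. This removes the loss of a derivative and allows the solution to be restarted in the same space.

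\subsection{Structure of the paper}

Section \ref{sec:law} introduces the pressure law. Section \ref{sec:lin} contains the linear estimates, and Section \ref{sec:dyn} proves Theorem \ref{thm:B}. In Section \ref{sec:groupoid} we return to the groupoid and prove Theorems \ref{thm:A} and \ref{thm:C}. Section \ref{sec:open} lists what remains open. We use freely the standard calculus of the classes $\Psi^m=\Psi^m_{1,0}(M)$, whose statements are uniform on bounded sets of symbols \cite[Chapter 7]{Tay}.

\section{Velocity distributions and the pressure law}\label{sec:law}

In this section we trade the constraint in \eqref{eq:ke} for a formula expressing $p$ through $f$.

\subsection{Notation}

Fix vector fields $E_1,\dots,E_\nu$ on $M$ with $\sum_i\ang{v,E_i}E_i=v$ for all $v\in TM$. They can be obtained by multiplying local orthonormal frames by functions whose squares sum to one. Let $\tilde E_i$ and $V_i$ be their horizontal and vertical lifts to $TM$. Together the lifts span the tangent spaces of $TM$, and
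\begin{equation}\label{eq:lifts}
\nabla q\cdot\nabla_vF=\sum_i(E_iq)\,V_iF,\qquad E_i\int F\,dv=\int\tilde E_iF\,dv .
\end{equation}
The second identity holds because parallel transport preserves $dv$. Write
\[
\T_p:=\partial_t+\mathcal X-\nabla p\cdot\nabla_v .
\]
The characteristics of $\T_p$ solve Newton's equation $\nabla_{\dot x}\dot x=-\nabla p$. Their flow from time $t$ to time $\tau$ is denoted by $Z_{\tau,t}$. It preserves the Liouville measure.

Set $k:=d+3$. By the Sobolev theorem, $H^s(M)\subset C^{k+2}(M)$, and the embedding $H^s(B_r)\subset C^{k+1}(B_r)$ is compact.

\subsection{The pressure law}

Let $\Lambda:=\sqrt{-\Delta}$, with negative powers defined to be zero on constants, and let $\Pi$ be the operator subtracting the mean. In terms of the moments
\[
\rho=\int f\,dv,\qquad J=\int vf\,dv,\qquad S=\int v\otimes v\,f\,dv
\]
define
\begin{equation}\label{eq:P}
\PP f:=\Lambda^{-2}\dv\dv S-2\Lambda^{-1}\dv J+\Pi\rho .
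\end{equation}

\begin{proposition}\label{prop:law}
Let $f\in C([0,T];H^s)$ be supported in a fixed $B_\varrho$, and let $p\in C([0,T];C^2)$ have zero mean. Suppose that $\T_pf=0$ and that $f(0)$ is admissible. Then $\rho\equiv1$ if and only if $p=\PP f$.
\end{proposition}

\begin{proof}
The moments satisfy $\partial_t\rho+\dv J=0$ and $\partial_tJ+\dv S+\rho\nabla p=0$. Hence $\sigma:=\rho-1$ has zero mean, $\sigma(0)=\partial_t\sigma(0)=0$, and
\[
(\partial_t+\Lambda)^2\sigma=\dv(\sigma\nabla p)+\Lambda^2(\PP f-p).
\]
If $\sigma=0$, this gives $p=\PP f$. Conversely, let $p=\PP f$ and put $\zeta:=(\partial_t+\Lambda)\sigma$. With $L^2$-norms,
\[
\frac12\frac d{dt}\big(\|\Lambda\sigma\|^2+\|\zeta\|^2\big)
=-\|\Lambda^{3/2}\sigma\|^2+\ang{\Lambda^{3/2}\sigma,\Lambda^{1/2}\zeta}-\|\Lambda^{1/2}\zeta\|^2+\ang{\zeta,\dv(\sigma\nabla p)}.
\]
The first three terms have a nonpositive sum, and the last is at most $C\|p\|_{C^2}\|\zeta\|\,\|\Lambda\sigma\|$. Gronwall's inequality gives $\sigma=0$.
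\end{proof}

It therefore suffices to solve the \emph{reduced system}
\begin{equation}\label{eq:red}
\T_pf=0,\qquad p=\PP f,
\end{equation}
which makes sense for arbitrary, not necessarily admissible, data. Expanding $J$ and $S$ in the fields $E_i$, we write $\PP$ as a finite sum
\begin{equation}\label{eq:Palpha}
\PP f=\sum_\alpha P_\alpha\int m_\alpha f\,dv ,
\end{equation}
where $m_\alpha\in C^\infty(TM)$ and the $P_\alpha\in\Psi^0$ are scalar classical operators. By \eqref{eq:P}, their principal symbols $\sigma_\alpha$ satisfy
\begin{equation}\label{eq:symb}
\sum_\alpha\sigma_\alpha(x,\xi)\,m_\alpha(x,v)=(1-i\ang{\omega,v})^2,\qquad\omega=\xi/|\xi| .
\end{equation}

\subsection{The stability function}

For any $g\in C^3$ supported in $B_r$, put
\[
\D_g:=1-\int g\,dv+(1+z)^2\F_g,\qquad\kappa(g):=\inf_{x,\,\omega,\,\re z>0}|\D_g| .
\]
For admissible $g$ this agrees with the margin defined in the introduction.

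\begin{lemma}\label{lem:D}
One has
\begin{equation}\label{eq:D}
\D_g(x,\omega,z)=1-\int_0^\infty e^{-zh}\int e^{-ih\ang{\omega,v}}(1-i\ang{\omega,v})^2\,i\ang{\omega,\nabla_vg}\,dv\,dh .
\end{equation}
The function $\D_g$ is continuous for $\re z\ge0$, and $|\kappa(g)-\kappa(g')|\le C_r\|g-g'\|_{C^3}$. An admissible $g$ is stable if and only if $\kappa(g)>0$.
\end{lemma}

\begin{proof}
Put $y=z+i\ang{\omega,v}$. Integrating in $h$ and then by parts in $v$, we find that the double integral equals
\[
\int g\,\frac{\partial}{\partial y}\frac{(1+z-y)^2}{y}\,dv=\int g\,\Big(1-\frac{(1+z)^2}{y^2}\Big)dv .
\]
This proves \eqref{eq:D}. The inner integral in \eqref{eq:D} is $O(\|g\|_{C^3}(1+h)^{-2})$, which gives the continuity and the Lipschitz bound. Finally, $\D_g\to1$ uniformly as $|z|\to\infty$, so the last claim follows by compactness.
\end{proof}

\section{Velocity averages and the linearized equation}\label{sec:lin}

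In this section we estimate solutions of the linear transport equation and invert the linearization of \eqref{eq:red}. Time ranges over $[0,T]$. We write $\ang\xi=(1+|\xi|^2)^{1/2}$ and
\[
W^n:=L^2\big(0,T;H^{n+1/2}(M)\big),\qquad n\ge-1 .
\]
Note that $W^{-1}$ is the dual of $W^0$.

\subsection{Smoothing by averaging}

Fix a radius $\varrho$. In this subsection constants depend only on $M$ and $\varrho$. Put
\[
\eta(p):=T+\int_0^T\|p(t)\|_{C^{k+2}}\,dt .
\]
We always assume that $\eta(p)\le\eta_0$ for a small constant $\eta_0\le1$. Then $|v|$ changes by at most $1/2$ along characteristics. Moreover, in charts, $Z_{\tau,t}-\mathrm{id}=O(\eta(p))$ in $C^{k+1}$ on a fixed large neighborhood of $B_\varrho$.

Let $m,b$ be time-dependent functions supported in $B_\varrho$, and write $\|m\|_j:=\sup_t\|m(t)\|_{C^j}$. For a function $\psi(t,x)$, regarded also as a function on $TM$, define
\[
\mathcal A[p;m,b]\psi\,(t,x):=\int_0^t\int_{T_xM}m(t,x,v)\,(b\psi)\big(\tau,Z_{\tau,t}(x,v)\big)\,dv\,d\tau .
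\]

\begin{lemma}\label{lem:avg}
As operators from $W^{-1}$ to $W^0$,
\[
\|\mathcal A[p;m,b]\|\le C\|m\|_k\|b\|_k,\qquad
\|\mathcal A[p;m,b]-\mathcal A[0;m,b]\|\le C\eta(p)\|m\|_{k+1}\|b\|_{k+1}.
\]
\end{lemma}

\begin{proof}
By a partition of unity applied to $m$, we may assume that all the characteristics involved stay over one chart, and we cut off $\psi$ outside that chart. Write $Z_{\tau,t}(x,v)=(x_\tau,v_\tau)$ and introduce the mean velocity
\[
w:=\frac{x-x_\tau}{t-\tau}=\frac1{t-\tau}\int_\tau^tv_{\tau'}\,d\tau' .
\]
Then $w-v=O(\eta(p))$ in $C^{k+1}$ as a function of $(x,v)$. Hence $v\mapsto w$ is a diffeomorphism on a ball containing the support of $m$, and
\begin{equation}\label{eq:amp}
\mathcal A[p;m,b]\psi\,(t,x)=\int_0^t\int_{\R^d}a(t,\tau,x,w)\,\psi\big(\tau,x-(t-\tau)w\big)\,dw\,d\tau .
\end{equation}
Here $a$ is the product of $m$, $b\circ Z_{\tau,t}$, the density $c(x)$ of $dv$ in the chart, and $|\det\partial v/\partial w|$. It is supported in a fixed compact set of $(x,w)$. With $a_0:=m(t,x,w)\,b(\tau,x,w)\,c(x)$, which does not depend on $p$, we have
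\[
\|a\|_{C^k_{x,w}}\le C\|m\|_k\|b\|_k,\qquad\|a-a_0\|_{C^k_{x,w}}\le C\eta(p)\|m\|_{k+1}\|b\|_{k+1}.
\]
So it suffices to bound the norm of an operator of the form \eqref{eq:amp} by $C\sup_{t,\tau}\|a\|_{C^k}$.

Normalize this supremum to be $1$. As $k=d+3$, the Fourier transform of $a$ in $(x,w)$ satisfies $|\hat a(t,\tau,\xi,\theta)|\le C\ang\xi^{-d-1}\ang\theta^{-2}$. Up to a constant factor, the Fourier transform of \eqref{eq:amp} at the frequency $\xi'$ is
\[
\int_0^t\int\hat a\big(t,\tau,\xi'-\xi,(t-\tau)\xi\big)\,\hat\psi(\tau,\xi)\,d\xi\,d\tau .
\]
Since $\ang{\xi'}\le C\ang{\xi'-\xi}\ang\xi$, its product with $\ang{\xi'}^{1/2}$ is bounded by
\[
C\int\ang{\xi'-\xi}^{-d-1/2}\int_0^t\frac{\ang\xi}{\ang{(t-\tau)\xi}^2}\;\ang\xi^{-1/2}|\hat\psi(\tau,\xi)|\,d\tau\,d\xi .
\]
Now $\int_0^1\ang\xi\ang{h\xi}^{-2}dh\le C$, and $\ang\xi^{-d-1/2}$ is integrable. Young's inequality, first in time and then in frequency, completes the proof.
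\end{proof}

\begin{lemma}\label{lem:smooth}
Let $F_0\in L^2$ and $G\in L^1_tL^2$ be supported in $B_\varrho$, and let $\psi\in L^2([0,T]\times M)$. If $\T_pF=G+b\psi$ and $F(0)=F_0$, then
\begin{align*}
\sup_t\|F(t)\|_{L^2}&\le C\mathcal E,\qquad\Big\|\int mF\,dv\Big\|_{W^0}\le C\|m\|_k\,\mathcal E,\\
\text{where}\quad\mathcal E&:=\|F_0\|_{L^2}+\|G\|_{L^1_tL^2}+\|b\|_k\|\psi\|_{W^{-1}} .
\end{align*}
\end{lemma}

\begin{proof}
By linearity it is enough to treat two cases. Suppose first that $F_0=0$ and $G=0$. Then $\int mF\,dv=\mathcal A[p;m,b]\psi$, and the second bound is Lemma \ref{lem:avg}. The first follows from the same lemma, because
\[
\|F(t)\|_{L^2}^2=2\int_0^t\int_M\psi\;\mathcal A[p;b,b]\psi\le C\|b\|_k^2\|\psi\|_{W^{-1}}^2 .
\]

Now suppose that $b=0$. The first bound follows from the invariance of the Liouville measure. For the second, take a test function $\psi'(t,x)$ and solve $\T_pF'=-m\psi'$ with $F'(T)=0$. After the reversal $(t,v)\mapsto(T-t,-v)$, the first case gives $\sup_t\|F'\|_{L^2}\le C\|m\|_k\|\psi'\|_{W^{-1}}$. It remains to use the identity
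\[
\int_0^T\!\!\int_{TM}\psi'mF=\int_{TM}F_0F'(0)+\int_0^T\!\!\int_{TM}GF' .\qedhere
\]
\end{proof}

\subsection{Inversion of the linearized pressure law}

Fix $r$ and take $\varrho=r+3$. The operator $\PP$ will only be applied to functions supported in $B_{r+2}$, so we multiply the weights $m_\alpha$ in \eqref{eq:Palpha} by a cutoff supported in $B_\varrho$ and equal to $1$ on $B_{r+2}$. For $g(t,x,v)$ supported in $B_{r+3/2}$ define
\[
K[p,g]q:=\PP F,\qquad\text{where}\quad\T_pF=\nabla q\cdot\nabla_vg,\quad F(0)=0 .
\]
Thus $K[p,g]=\sum_{\alpha,i}P_\alpha\,\mathcal A[p;m_\alpha,V_ig]\,E_i$.

Let $f_*\in C^\infty(TM)$ be independent of time and supported in $B_{r+1}$, and put $K_*:=K[0,f_*]$. Constants marked with a star may depend on $f_*$. Lemma \ref{lem:avg} gives
\begin{equation}\label{eq:compare}
\|K[p,g]-K_*\|_{W^0\to W^0}\le C\|g-f_*\|_{k+1}+C_*\eta(p).
\end{equation}

\begin{proposition}\label{prop:inv}
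Assume that $\kappa(f_*)\ge\kappa/2>0$, and let $n\ge0$. Then for all sufficiently small $T$, depending on $f_*$ and $n$, the following holds.
\begin{enumerate}
\item The operator $I-K_*$ is bounded and invertible on $W^n$. The norm of its inverse is at most $Q:=e\,(2+16/\kappa)$.
\item For any scalar differential operator $D$ on $M$ of order at most $n$, one has $\|[D,K_*]\|_{W^n\to W^0}\le C_{*,D}\,T$.
\end{enumerate}
\end{proposition}

Here $H^\sigma(M)$ carries the norm $\|\ang\Lambda^\sigma u\|_{L^2}$. It is important that $Q$ does not depend on $f_*$.

\begin{proof}
Let $\Gamma_h$ be the geodesic flow. Then $K_*q(t)=\int_0^tK(t-\tau)q(\tau)\,d\tau$, where for $0\le h\le\eta_0$
\[
K(h)=\sum_\alpha P_\alpha U_\alpha(h),\qquad U_\alpha(h)q=\int m_\alpha\cdot(\nabla q\cdot\nabla_vf_*)\circ\Gamma_{-h}\;dv .
\]
Let $\chi$ be an element of a partition of unity on $M$. The change of variables in \eqref{eq:amp} gives, in a chart,
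\[
\chi U_\alpha(h)q\,(x)=\sum_l\int a_l(h,x,w)\,(\partial_lq)(x-hw)\,dw ,
\]
with $a_l$ smooth up to $h=0$ and compactly supported in $(x,w)$. This is a pseudodifferential operator with full symbol $c_h=\sum_li\xi_l\,\hat a_l(h,x,h\xi)$, the hat now denoting the Fourier transform in $w$. Replacing $a_l(h,\cdot)$ by $a_l(0,\cdot)$, we obtain the symbol
\[
c_h^0(x,\xi)=\chi(x)\int e^{-ih\ang{\xi,v}}\,m_\alpha\,i\ang{\xi,\nabla_vf_*}\,dv .
\]
The functions $\hat a_l$ are Schwartz in their last variable, and $h\ang\xi\le\ang{h\xi}$. Therefore, for all multi-indices $\beta,\beta'$,
\begin{equation}\label{eq:ch}
|\partial_x^{\beta'}\partial_\xi^\beta c_h|\le C_*\frac{\ang\xi^{1-|\beta|}}{\ang{h\xi}^2},\qquad
|\partial_x^{\beta'}\partial_\xi^\beta(c_h-c_h^0)|\le C_*\frac{\ang\xi^{-|\beta|}}{\ang{h\xi}^2}.
\end{equation}
In particular, $K(h)$ is a bounded family of scalar operators in $\Psi^1$. Then $[D,K(h)]$ is bounded in $\Psi^n$, and integration in time proves the second statement.

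For the first statement, consider the Laplace transform $\hat K(\lambda):=\int_0^{\eta_0}e^{-\lambda h}K(h)\,dh$ for $\re\lambda>0$. The family $(\re\lambda)\hat K(\lambda)$ is bounded in $\Psi^1$. Since $\int_0^{\eta_0}\ang{h\xi}^{-2}dh\le C\ang\xi^{-1}$, the estimates \eqref{eq:ch} show that $\hat K(\lambda)$ is bounded in $\Psi^0$. They also show that replacing $c_h$ by $c_h^0$ changes its symbol by a bounded family of order $-1$. The same is true, for $|\xi|\ge1$, if the integral of $e^{-\lambda h}c_h^0$ is extended to $h=\infty$. By \eqref{eq:symb} and \eqref{eq:D}, the symbol of $I-\hat K(\lambda)$ for $|\xi|\ge1$ is thus
\[
\D_{f_*}\big(x,\xi/|\xi|,\lambda/|\xi|\big)
\]
modulo a bounded family of order $-1$. This function has modulus at least $\kappa/2$.

Put $\sigma=n+1/2$ and $L=L(\lambda):=\ang\Lambda^\sigma(I-\hat K(\lambda))\ang\Lambda^{-\sigma}$. This operator has the same principal symbol. G\aa rding's inequality for $L^*L$ gives, uniformly in $\lambda$,
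\[
\|Lu\|^2\ge\frac{\kappa^2}8\|u\|^2-C_*\|u\|_{H^{-1/2}}^2,
\]
where unmarked norms are those of $L^2(M)$. Split $u=u_{\rm lo}+u_{\rm hi}$ by the spectral projections of $\ang\Lambda$ below and above a level $\Omega$. For $\Omega$ large, independently of $\lambda$, we get $\|Lu_{\rm hi}\|\ge\frac\kappa4\|u_{\rm hi}\|$. Since $(\re\lambda)(I-L)$ is bounded in $\Psi^1$, both $\|((I-L)u)_{\rm lo}\|$ and $\|(I-L)u_{\rm lo}\|$ are at most $\epsilon\|u\|$, where $\epsilon=C_*\Omega/\re\lambda$. Consequently
\[
\|u_{\rm lo}\|\le\|Lu\|+\epsilon\|u\|,\qquad
\frac\kappa4\|u_{\rm hi}\|\le\|Lu\|+\|Lu_{\rm lo}\|\le2\|Lu\|+2\epsilon\|u\| .
\]
Hence there is $\gamma>0$ such that $\|u\|\le(2+16/\kappa)\|Lu\|$ for $\re\lambda\ge\gamma$. The same argument applies to $L^*$. So $I-\hat K(\lambda)$ is invertible on $H^\sigma$ for $\re\lambda\ge\gamma$, and its inverse is holomorphic in $\lambda$, with norm at most $2+16/\kappa$.

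By the Paley--Wiener theorem, the Laplace transform identifies $e^{\gamma t}L^2(\R_+;H^\sigma)$ with the Hardy space of $H^\sigma$-valued functions on $\re\lambda>\gamma$. Extend $K(h)$ by zero for $h>\eta_0$. Then $I-K_*$ is bounded and invertible on this weighted space, with the same bound for the inverse. Both operators are given by bounded holomorphic multipliers, so they are causal: they preserve the property of vanishing on $[0,T]$. They therefore descend to mutually inverse operators on $W^n$. For $T\le\min(\eta_0,1/\gamma)$, removing the weight costs at most a factor $e$.
\end{proof}

\section{Dynamics of velocity distributions}\label{sec:dyn}

In this section we solve the reduced system \eqref{eq:red} by a fixed point argument for the pressure. Let $\K(r,N,\kappa)$ be the set of all $f_0$, admissible or not, that are supported in $B_r$ and satisfy $\|f_0\|_{H^s}\le N$ and $\kappa(f_0)\ge\kappa$. For given $f_0$ and $p$, put
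\[
f[p](t):=f_0\circ Z_{0,t},\qquad\Phi(p):=\PP f[p] .
\]
Solutions of \eqref{eq:red} correspond to fixed points of $\Phi$.

\subsection{Estimates for the pressure map}

Fix $\K=\K(r,N,\kappa)$, an integer $n\ge s$, and parameters $\delta\in(0,1)$ and $R>0$. The set $\K$ is precompact in $C^{k+1}$. So there are finitely many smooth functions $f_*$, supported in $B_{r+1}$, such that every $f_0\in\K$ is within $\delta$ of one of them in $C^{k+1}$. By Lemma \ref{lem:D} we have $\kappa(f_*)\ge\kappa/2$ if $\delta$ is small.

Below, $C$ depends only on $M,r,N,\kappa,n$. The constants $C_*$, and the required smallness of $T$, may also depend on $R$ and on the finite set of functions $f_*$. If $\|p\|_{W^s}\le R$, then $\eta(p)\le C_*T^{1/2}$. Splitting $f[p]-f_*=(f_0-f_*)\circ Z_{0,t}+(f_*\circ Z_{0,t}-f_*)$, we obtain for small $T$
\[
\|f[p]\|_{k+1}\le C,\qquad\|f[p]-f_*\|_{k+1}\le C\delta+C_*T^{1/2}.
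\]
By \eqref{eq:compare}, for any $p,p'$ with $\|p\|_{W^s},\|p'\|_{W^s}\le R$,
\begin{equation}\label{eq:small}
\|K[p,f[p']]-K_*\|_{W^0\to W^0}\le C\delta+C_*T^{1/2}.
\end{equation}

\begin{lemma}\label{lem:high}
Let $\ell\in\{s,n\}$, let $f_0\in\K\cap H^\ell$, and let $p\in W^\ell$ with $\|p\|_{W^s}\le R$. For small $T$,
\begin{align}
\sup_t\|f[p]\|_{H^\ell}&\le C\big(\|f_0\|_{H^\ell}+\|p\|_{W^\ell}\big),\label{eq:h1}\\
\|\Phi(p)-K_*p\|_{W^\ell}&\le C\|f_0\|_{H^\ell}+(C\delta+C_*T^{1/2})\|p\|_{W^\ell}.\label{eq:h2}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $f_0$ and $p$ are smooth, with $f_0$ supported in $B_{r+1}$. Indeed, under approximation the functions $f[p]$ converge uniformly, and the left-hand sides are weakly lower semicontinuous.

Write $f=f[p]$. Let $Y^I$ be a word of length $|I|\le\ell$ in the fields $\tilde E_i,V_i$. If all its letters are horizontal, let $E^I$ be the corresponding word in the $E_i$ and put $q_I=E^Ip$. Otherwise put $q_I=0$. In both cases $q_I=Y^Ip$, where $p$ is regarded as a function on $TM$. Applying $Y^I$ to $\T_pf=0$ and using \eqref{eq:lifts}, we get
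\begin{equation}\label{eq:comm}
\T_pY^If=\nabla q_I\cdot\nabla_vf+G_I .
\end{equation}
The displayed term on the right is the only one that can contain $\ell+1$ derivatives of $p$. Up to smooth coefficients, the remainder $G_I$ is a sum of terms $\partial^lf$ with $l\le\ell$, coming from $[Y^I,\mathcal X]$, and of terms
\[
\partial^jp\;\partial^lf,\qquad1\le j,l\le\ell,\quad j+l\le\ell+2 .
\]
If $j=1$ or $l=1$, we estimate the corresponding factor in $L^\infty$. Otherwise we apply Moser's inequality \cite[Chapter 13]{Tay},
\[
\|\partial^{i}\varphi\,\partial^{i'}\varphi'\|_{L^2}\le C\big(\|\varphi\|_{L^\infty}\|\varphi'\|_{H^{i+i'}}+\|\varphi'\|_{L^\infty}\|\varphi\|_{H^{i+i'}}\big),
\]
to $\varphi=\partial^2p$ and $\varphi'=\partial^2f$ on $B_\varrho$. Since $\|f\|_{C^2}\le C$, the result is
\begin{equation}\label{eq:G}
\|G_I\|_{L^1_tL^2}\le C\eta(p)\sup_t\|f\|_{H^\ell}+CT^{1/2}\|p\|_{W^\ell}.
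\end{equation}
We also have $\|V_if\|_k\le C$ and $\|E_iq_I\|_{W^{-1}}\le C\|p\|_{W^\ell}$. Apply Lemma \ref{lem:smooth} to \eqref{eq:comm}, sum over $I$, and absorb the first term of \eqref{eq:G}. This proves \eqref{eq:h1}.

Now let $Y^I$ be horizontal. By \eqref{eq:comm},
\[
\PP Y^If=K[p,f]E^Ip+\PP F_I,\qquad\text{where}\quad\T_pF_I=G_I,\quad F_I(0)=Y^If_0 .
\]
By \eqref{eq:lifts} and \eqref{eq:Palpha}, the difference $\mathcal R_I:=E^I\PP f-\PP Y^If$ consists of two kinds of terms: operators $P_\alpha$ applied to moments of derivatives of $f$ of order at most $\ell-1$, and commutators $[E^I,P_\alpha]\in\Psi^{\ell-1}$ applied to moments of $f$. Thus $\|\mathcal R_I\|_{H^1}\le C\|f\|_{H^\ell}$ at each time, and $\|\mathcal R_I\|_{W^0}\le CT^{1/2}\sup_t\|f\|_{H^\ell}$. Altogether,
\[
E^I\big(\Phi(p)-K_*p\big)=\big(K[p,f]-K_*\big)E^Ip-[E^I,K_*]p+\PP F_I+\mathcal R_I .
\]
In $W^0$, we estimate the first term by \eqref{eq:small}, the second by Proposition \ref{prop:inv}, and the third by Lemma \ref{lem:smooth} and \eqref{eq:G}. Using \eqref{eq:h1}, taking $T$ so small that $C_*T^{1/2}\le1$, and summing over $|I|\le\ell$, we obtain \eqref{eq:h2}.
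\end{proof}

\subsection{Existence and uniqueness}

For the moment, a solution of \eqref{eq:red} is a pair with $p\in W^s$, $f=f[p]\in L^\infty_tH^s$ and $p=\PP f$. Such an $f$ is continuous in time with values in $C^{k+1}$, and a bound on $f$ in $L^\infty_tH^n$ holds at every time by weak continuity.

\begin{proposition}\label{prop:local}
\begin{enumerate}
\item For each $n\ge s$ there are $T_n$ and $C_n$, depending only on $M,r,N,\kappa,n$, such that every $f_0\in\K\cap H^n$ gives a solution of \eqref{eq:red} on $[0,T_n]$ satisfying \eqref{eq:tame}.
\item Two solutions with data in $\K$ and with pressures bounded by $R$ in $W^s$ satisfy \eqref{eq:lip} on a time interval depending only on $M,r,N,\kappa,R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the map
\[
\mathcal N(p):=(I-K_*)^{-1}\big(\Phi(p)-K_*p\big),
\]
which has the same fixed points as $\Phi$. Let $C$ be a common constant for \eqref{eq:small} and \eqref{eq:h2}, and let $Q$ be as in Proposition \ref{prop:inv}. We make the choices in the following order. First choose $\delta$ with $QC\delta\le1/4$; this fixes the functions $f_*$. Next put $R=2QCN$. Finally choose $T$ so small that $QC_*T^{1/2}\le1/4$ and that Proposition \ref{prop:inv} holds on $W^0$, $W^s$ and $W^n$.

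By \eqref{eq:h2}, the map $\mathcal N$ preserves the set
\[
\big\{p:\ \|p\|_{W^s}\le R,\ \ \|p\|_{W^n}\le2QC\|f_0\|_{H^n}\big\},
\]
which is closed in $W^0$. For $p,p'$ in this set,
\begin{equation}\label{eq:diff}
\T_p\big(f[p]-f[p']\big)=\nabla(p-p')\cdot\nabla_vf[p'],
\end{equation}
so that $\Phi(p)-\Phi(p')=K[p,f[p']](p-p')$. By \eqref{eq:small}, $\mathcal N$ is a contraction in $W^0$ with ratio $1/2$. Its fixed point is the required solution, and \eqref{eq:tame} follows from \eqref{eq:h1}. None of the choices involved $\|f_0\|_{H^n}$.

For the second statement, choose $f_*$ close to $f_0'$, and choose $\delta$ and $T$ as above for the given $R$. Identity \eqref{eq:diff} remains valid for solutions $f,f'$ with different data. Hence $q=p-p'$ satisfies
\[
(I-K_*)q=\big(K[p,f']-K_*\big)q+\PP\big((f_0-f_0')\circ Z_{0,t}\big).
\]
Proposition \ref{prop:inv}, estimate \eqref{eq:small} and Lemma \ref{lem:smooth} give $\|q\|_{W^0}\le\frac12\|q\|_{W^0}+C\|f_0-f_0'\|_{L^2}$. Another application of Lemma \ref{lem:smooth} to \eqref{eq:diff} yields \eqref{eq:lip}.
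\end{proof}

\begin{theorem}\label{thm:wp}
Statements 1--3 of Theorem \ref{thm:B} hold for the reduced system \eqref{eq:red} on an interval $[0,T]$, for all data in $\K(r,N,\kappa)$. For admissible data they hold for equation \eqref{eq:ke} on $[-T,T]$.
\end{theorem}

\begin{proof}
\emph{A common time of existence.} Apply Proposition \ref{prop:local} with $n=s$. We have $\|f(t)-f_0\|_{C^3}\le C\eta(p)$. By Lemma \ref{lem:D} we can therefore decrease $T$, uniformly on $\K$, so that
\[
f(t)\in\K':=\K(r+1,C_sN,\kappa/2)\qquad\text{for all }t\in[0,T].
\]
Any other solution with the same data coincides with $f$. Indeed, the second part of the proposition, applied at the last time up to which the two agree, shows that they agree a little longer.

Now apply the proposition to the class $\K'$ on consecutive time intervals. Their length depends on $n$, but not on the $H^n$-norm of the solution. By uniqueness, the solutions so obtained are restrictions of $f$. Finitely many steps give \eqref{eq:tame} for every $n$, as well as \eqref{eq:lip}, on the whole of $[0,T]$.

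\emph{Continuity.} We use the Bona--Smith argument \cite{BS} in its frequency envelope form \cite{IT}. Embed $B_{r+2}$ in a closed Riemannian manifold of the same dimension. Let $\Pi_j$ be the spectral projection of its Laplacian to frequencies at most $2^j$, with $\Pi_{-1}=0$, and let $\Delta_j=\Pi_j-\Pi_{j-1}$. Choose a cutoff $\chi$ supported in $B_{r+1}$ and equal to $1$ on $B_r$, and put $f_0^j:=\chi\Pi_jf_0$. There is $j_0$, the same for all $f_0\in\K$, such that $f_0$ and all $f_0^j$ with $j\ge j_0$ lie in a fixed class $\K(r+1,CN,\kappa/2)$. Decrease $T$ so that the first step applies to this class, and let $f^j$ be the solution with data $f_0^j$.

For $f_0\in H^n$, the sequence $c_j:=\sum_i2^{-|i-j|}2^{in}\|\Delta_if_0\|_{L^2}$ is square summable, and
\[
\|f_0^{j+1}-f_0^j\|_{L^2}\le C2^{-jn}c_j,\qquad\|f_0^j\|_{H^{n+1}}\le C2^jc_j .
\]
By \eqref{eq:lip}, and by \eqref{eq:tame} with $n+1$ in place of $n$, the difference $f^{j+1}-f^j$ obeys the same two bounds at all times. Hence $2^{in}\|\Delta_i(f^{j+1}-f^j)\|_{L^2}\le C2^{-|i-j|}c_j$. Since $f^j\to f$ in $L^2$ by \eqref{eq:lip}, summation gives
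\[
\sup_t\|f-f^{j}\|_{H^n}^2\le C\sum_{i\ge j}c_i^2 .
\]
The right-hand side tends to zero uniformly for $f_0$ in a compact subset of $H^n$. For fixed $j$, interpolation between $L^2$ and $H^{n+1}$ shows that $f^j\in C([0,T];H^n)$ and that $f^j$ depends continuously on $f_0$ in this space. The same is therefore true of $f$. If $f_0$ is smooth, then $f$ and $p=\PP f$ are continuous in time with values in every $H^n$, and the equation shows that they are smooth in $t$.

\emph{The constraint.} For admissible data, \eqref{eq:red} is equivalent to \eqref{eq:ke} by Proposition \ref{prop:law}. The reversal $(t,v)\mapsto(-t,-v)$ preserves \eqref{eq:ke}, admissibility and $\kappa(f_0)$, which takes care of negative times.
\end{proof}

\section{Geodesics on the groupoid}\label{sec:groupoid}

In this section we recover the individual phases from the pressure, exhibit stable velocities, and show that instability is an obstruction.

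\subsection{Reconstruction of the phases}

\begin{theorem}\label{thm:geod}
Let $(\rho^0_a,u^0_a)\in\gvect(M)$ be stable, with velocity distribution $f_0$. Then system \eqref{eq:gf} has a unique uniformly smooth solution with these data on an interval $[-T,T]$. The flows $\phi_a(t)$ of the fields $u_a$ form a geodesic in the source fiber of $\gdiff(M)$. The time $T$ depends only on $M$, on upper bounds for $\|f_0\|_{H^s}$ and $\sup_a\|u^0_a\|_{C^1}$, and on a lower bound for $\kappa(f_0)$.
\end{theorem}

\begin{proof}
The distribution $f_0$ is admissible and is supported in $B_r$, where $r=\sup_a\|u_a^0\|_{C^0}$. Let $(f,p)$ be the smooth solution given by Theorem \ref{thm:wp}, and let $\pi\colon TM\to M$ be the projection. Regarding $u_a^0$ as a map $M\to TM$, set
\[
\phi_a(t):=\pi\circ Z_{t,0}\circ u^0_a .
\]
After decreasing $T$, these maps are $C^1$-close to the identity uniformly in $a$, and so they are diffeomorphisms. Define $u_a:=\dot\phi_a\circ\phi_a^{-1}$ and $\rho_a\vol:=(\phi_a)_*(\rho^0_a\vol)$. These families are uniformly smooth. They satisfy the first two equations of \eqref{eq:gf}, because the curves $t\mapsto\phi_a(t,x)$ solve Newton's equation. Their velocity distribution at time $t$ is the push-forward of $f_0$ by $Z_{t,0}$, that is, $f(t)$. Hence $\int_A\rho_a\,da=\int f\,dv=1$. Thus $\phi(t)$ lies in $\gdiff(M)$, and it is a geodesic by Theorem \ref{thm:IK}.

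Conversely, take any uniformly smooth solution with the same data and with pressure $p'$. Its particles follow the characteristics of $\T_{p'}$. So its velocity distribution is the smooth function $f[p']$, which solves \eqref{eq:ke}. By Theorem \ref{thm:wp} we have $p'=p$, and the pressure determines the maps $\phi_a$.
\end{proof}

\subsection{Stable initial velocities}

We use Pr\'ekopa's theorem \cite{Pr}: the image of a log-concave density under a surjective affine map is log-concave. The following lemma is a variant of the classical one-bump criterion \cite{Pen}.

\begin{lemma}\label{lem:logconc}
A smooth compactly supported admissible $f\ge0$ that is log-concave on each tangent space is stable.
\end{lemma}

\begin{proof}
Fix $x$ and $\omega$, and let $g(y)$ be the image of $f(x,\cdot)$ under $v\mapsto\ang{\omega,v}$. It is smooth, compactly supported and log-concave. With $c=iz$,
\[
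-\F_f=\int\frac{g(y)\,dy}{(y-c)^2}=\int\frac{g'(y)\,dy}{y-c}=:\mathcal I(c).
\]
Let $y_0$ be a maximum point of $g$, so that $(y-y_0)g'(y)\le0$. For $\im c>0$, the number
\[
(c-y_0)\,\mathcal I(c)=\int\frac{(y-y_0)g'(y)}{y-c}\,dy
\]
has negative imaginary part, so $\mathcal I(c)\ne0$. For real $c$, the boundary value of $\mathcal I$ has imaginary part $\pi g'(c)$. If $g'(c)=0$, log-concavity leaves two cases. Either $c$ is a maximum point, and then $\mathcal I(c)=\int g'(y)(y-c)^{-1}dy<0$. Or $g(c)=0$, and then $\mathcal I(c)=\int g(y)(y-c)^{-2}dy>0$.
\end{proof}

Let now $A$ be the closed unit ball in $\R^\nu$, with the probability measure $da$ whose density is proportional to $\exp(-1/(1-|a|^2))$. Let all phases have mass $\int_M\vol$. Consider the elements of $\gvect(M)$ that are smooth on $M\times A$, with the $C^\infty$ topology.

\begin{proposition}\label{prop:open}
The stable elements for which all the maps $a\mapsto u_a(x)$ are submersions $A\to T_xM$ form an open subset of $\gvect(M)$. For every smooth divergence-free field $u$ and every $\varepsilon>0$, this subset contains the element
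\[
\rho_a=1,\qquad u_a=u+\varepsilon\sum_ia_iE_i .
\]
\end{proposition}

\begin{proof}
Being a submersion is an open condition. The density of $da$ extends by zero to a smooth function on $\R^\nu$. So, for submersions, the velocity distribution is a fiber integral of a smooth compactly supported density. It is therefore smooth, and it depends continuously on $(\rho_a,u_a)$. Stability is an open condition by Lemma \ref{lem:D}.

In the example, $\int_A\rho_au_a\,da=u$ is divergence-free. The maps $a\mapsto u_a(x)$ are affine and surjective, and the density of $da$ is log-concave. Hence Lemma \ref{lem:logconc} applies.
\end{proof}

\subsection{Unstable initial velocities}

\begin{theorem}\label{thm:sharp}
Let $f_0$ be smooth, admissible and supported in $B_r$, and suppose that $\F_{f_0}(x_0,\omega_0,z_0)=0$ with $\re z_0>0$. Let $\mathcal U$ be a $C^\infty$-neighborhood of $f_0$ among admissible data supported in $B_r$. Then there is no $T>0$ such that the data in $\mathcal U$ have solutions on $[0,T]$ that are supported in a common ball, are uniformly bounded in $C([0,T];H^s)$, and satisfy \eqref{eq:lip} with a common constant.
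\end{theorem}

\begin{proof}
Suppose that such a $T$ exists. Use normal coordinates $x$ centered at $x_0$, and let $v$ denote components in a local orthonormal frame that agrees with the coordinate frame at $x_0$. The function $(z_0+i\ang{\omega_0,v})^{-1}$ is not affine on any open set. So there is a real $\theta\in C_c^\infty$, supported where $f_0(x_0,\cdot)>0$, with
\[
\int\theta\,dv=0,\qquad\int v\,\theta\,dv=0,\qquad\int\frac{\theta\,dv}{z_0+i\ang{\omega_0,v}}\ne0 .
\]
Take a nonzero real $\chi\in C_c^\infty(\R^d)$. For each large $j$, choose $\varepsilon_j>0$ so small that
\[
f_0^j:=f_0+\varepsilon_j\,j^{d/2}\chi(jx)\,\theta(v)\in\mathcal U .
\]
These data are admissible, and they can be taken nonnegative if $f_0$ is. Let $(f^j,p^j)$ and $(f,p)$ be the solutions with data $f_0^j$ and $f_0$. Put $g^j=(f^j-f)/\varepsilon_j$ and $q^j=(p^j-p)/\varepsilon_j=\PP g^j$. By \eqref{eq:lip}, both sequences are bounded in $L^\infty_tL^2$. They satisfy
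\[
\T_{p^j}g^j=\nabla q^j\cdot\nabla_vf,\qquad\int g^j\,dv=0 ,
\]
and the pressures $p^j=\PP f^j$ are bounded in $L^\infty_tC^1$.

Rescale by considering $j^{-d/2}g^j(t/j,y/j,v)$ and $j^{-d/2}q^j(t/j,y/j)$. In the rescaled equation, the coefficients of the $v$-derivatives of $g^j$ are $O(1/j)$, together with their $v$-divergence. The other coefficients converge in $C^1_{\rm loc}$ with respect to $(y,v)$, locally uniformly in $t$, to their values at $t=0$, $x=x_0$. A subsequence therefore converges weakly to a pair $g,q\in L^\infty(\R_+;L^2)$, with $g$ compactly supported in $v$, such that
\[
\partial_tg+v\cdot\nabla_yg=\nabla_yq\cdot\nabla_vf_0(x_0,v),\qquad\int g\,dv=0,\qquad g(0)=\chi\theta .
\]

Take the Fourier transform in $y$ and the Laplace transform in $t$. For almost every $\xi$, the transforms $\tilde g(\lambda,\xi,\cdot)$ and $\tilde q(\lambda,\xi)$ are holomorphic in $\re\lambda>0$, and
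\[
(\lambda+i\ang{\xi,v})\,\tilde g=\hat\chi(\xi)\,\theta+i\tilde q\,\ang{\xi,\nabla_vf_0(x_0,v)} .
\]
Divide by $\lambda+i\ang{\xi,v}$ and integrate in $v$. Since $\int\tilde g\,dv=0$, we get
\[
\hat\chi(\xi)\int\frac{\theta\,dv}{\lambda+i\ang{\xi,v}}=\tilde q(\lambda,\xi)\;\F_{f_0}\big(x_0,\xi/|\xi|,\lambda/|\xi|\big).
\]
By Hurwitz's theorem, $\F_{f_0}(x_0,\omega,\cdot)$ has a zero close to $z_0$ for every $\omega$ close to $\omega_0$. At such a zero the integral on the left does not vanish. Hence $\hat\chi=0$ almost everywhere on an open cone. This is impossible, because $\hat\chi$ is real-analytic and not identically zero.
\end{proof}

\section{Open problems}\label{sec:open}

The results above leave several questions unanswered.

\smallskip
-- Decide the borderline case, in which $\F_{f_0}$ vanishes only on the imaginary axis.

\smallskip
-- Find the optimal Sobolev exponent in Theorem \ref{thm:B}, where we made no attempt to lower $s=2d+5$. Allow distributions with unbounded support, such as Maxwellians.

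\smallskip
-- The geodesics given by Proposition \ref{prop:open} exist for a time that may shrink as $\varepsilon\to0$. Determine whether they persist for a fixed time and converge to Arnold's geodesic with initial velocity $u$.

\smallskip
-- Extend the existence theorem to the groupoids on manifolds with boundary constructed in \cite{Gi}.

\end{document}
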